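\documentclass[reqno]{amsart}
\usepackage{amsmath, amsthm, amssymb, enumerate}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\numberwithin{equation}{section}
\numberwithin{table}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CG}{\C[G]}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Cay}{Cay}

\begin{document}

\title{Counting Schur Rings over Finite Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Schur rings have been counted over several families of cyclic groups. We show that an arbitrary group of order $n$ has at most $2^{O(n)}$ Schur rings, and that at most $\exp(O(\sqrt n\log^2n))$ of them come from permutation groups. It follows that at most $2^{3n/4+o(n)}$ of its Cayley digraphs have an automorphism outside the group. This is the conjecture of Babai and Godsil with the best possible exponent, and the proof does not use the classification of finite simple groups. The same method proves the conjecture of McKay and Praeger, that almost all vertex-transitive graphs are Cayley graphs, for a set of orders of density one.
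\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finite group of order $n\ge2$. For $C\subseteq G$, write $\overline C=\sum_{g\in C}g\in\CG$. Given a partition $\{C_1,\ldots,C_r\}$ of $G$, the span $S$ of $\overline{C_1},\ldots,\overline{C_r}$ is called a \emph{Schur ring} over $G$, with \emph{classes} $C_1,\ldots,C_r$, provided that
\begin{enumerate}
\item $\{1\}$ is a class,
\item the inverse of every class is a class,
\item $S$ is closed under multiplication.
\end{enumerate}
The first examples came from permutation groups. If $\Gamma\le\Sym(G)$ contains the right regular representation of $G$, then the orbits of the stabilizer of $1$ in $\Gamma$ are the classes of a Schur ring \cite[Theorem 24.1]{Wielandt}. Rings of this kind are called \emph{Schurian}. Many Schur rings are not Schurian \cite{HHP}.

How many partitions of $G$ afford a Schur ring? Misseldine \cite{Misseldine} answered this with recursive formulas when $G$ is cyclic of prime power order. Further cyclic groups are treated in \cite{KMS, MisseldineII}, and Ziv-Av \cite{ZivAv} settled all groups of order at most $63$ by computer. The formulas depend on the classification of Leung and Man \cite{LeungII, LeungI}, which has no counterpart for general groups. For an arbitrary group we know of no earlier bound substantially better than the number of all partitions, which is $\exp((1+o(1))n\log n)$.

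In this paper we obtain bounds that hold for every finite group, with absolute constants. They are collected in Table \ref{tab:bounds}. For $k\le\sqrt n$, the second bound is best possible up to the power of the logarithm.

\begin{table}[hbtp]
\caption{Upper bounds for an arbitrary group of order $n$}\label{tab:bounds}
\begin{center}
\begin{tabular}{|c|c|c|}
\hline
Schur rings counted & Upper bound & Theorem\\\hline
all & $2^{O(n)}$ & \ref{thm:all}\\\hline
those with all classes of size at most $k$ & $\exp(O(k\log^3(2n/k)))$ & \ref{thm:all}\\\hline
the Schurian ones & $\exp(O(\sqrt n\log^2n))$ & \ref{thm:schurian}\\\hline
\end{tabular}
\end{center}
\end{table}

The last bound bears on two conjectures about symmetric graphs. Babai and Godsil \cite{BabaiGodsil} conjectured that for almost all of the $2^n$ subsets $X$ of $G$, the automorphism group of the Cayley digraph $\Cay(G,X)$ is just $G$. Morris and Spiga \cite{MorrisSpiga} proved this using the classification of finite simple groups. They bounded the number of exceptions by $2^{n-cn^{0.499}/\log^3n+2}$ for a constant $c>0$, and Gan, Spiga, and Xia \cite{GSX} improved this slightly. A bound of the form $2^{3n/4+o(n)}$ was known for abelian groups \cite{DSV}. Theorem \ref{thm:BG} gives
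\[2^{3n/4+O(\sqrt n\log^2n)}\]
for all groups, and the constant $3/4$ cannot be lowered. In Corollary \ref{cor:generic} we prove a combinatorial strengthening of the conjecture: almost every subset of $G$ lies in no proper Schur ring at all, Schurian or not. A closely related result for cyclic groups is due to Verbitsky and Zhukovskii \cite{VZ}.

The second conjecture, due to McKay and Praeger \cite{McKayPraeger}, says that almost all vertex-transitive graphs are Cayley graphs. To our knowledge it is open. Suppose that $n$ has a prime divisor $p\ge\log^5n$. Theorem \ref{thm:MP} shows that the proportion of non-Cayley graphs among the isomorphism classes of vertex-transitive graphs of order $n$ is then at most
\[2^{-n/16+o(n)}.\]
The hypothesis fails for at most $x^{4/5+o(1)}$ integers $n\le x$, by the standard estimate for smooth numbers \cite{HT}. We do not settle the remaining orders, which include the powers of $2$. In particular, we do not obtain the form of the conjecture in which all orders up to $x$ are counted together.

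Both of our methods produce a short description of each object to be counted. In Sections \ref{sec:schurian} and \ref{sec:VT}, the description consists of the values of a few random automorphisms on a small set of points. In Sections \ref{sec:entropy} and \ref{sec:all} no automorphisms are available, so we adjoin the classes one at a time and bound the number of choices at each step by the increase of an entropy. Throughout, logarithms are natural and all implied constants are absolute.

\section{Orbitals and Schur Rings}\label{sec:prelim}

Let $V$ be a set of $n$ points and let $\Gamma\le\Sym(V)$. The orbits of $\Gamma$ on $V\times V$ are its \emph{orbitals}, and they form its \emph{orbital partition}. Two partitions of $V\times V$ are \emph{isomorphic} if a permutation of $V$ carries one to the other.

Suppose that $\Gamma$ is transitive, and let $P=\Gamma_\alpha$ be a point stabilizer. The orbitals correspond to the orbits of $P$, which are called \emph{suborbits}, and their number is the \emph{rank} of $\Gamma$. Reversing an orbital pairs each suborbit with one of the same length. The suborbit of $\beta$ is paired with itself exactly when some element of $\Gamma$ interchanges $\alpha$ and $\beta$. The fixed points of $P$ form a block $F$. Its setwise stabilizer is $N_\Gamma(P)$, and $N_\Gamma(P)/P$ acts regularly on $F$. Since all other suborbits have at least two points,
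\begin{equation}\label{eq:rank}
\text{the rank of $\Gamma$ is at most } (n+|F|)/2.
\end{equation}
If $\Gamma$ is not regular, then $|F|\le n/2$, and so the rank is at most $3n/4$.

We identify $G$ with its right regular representation. For $X\subseteq G$, the \emph{Cayley digraph} $\Cay(G,X)$ has vertex set $G$ and arcs $(b,a)$ with $ab^{-1}\in X$. If $G\le\Gamma\le\Sym(G)$, then the orbitals of $\Gamma$ are the arc sets of the digraphs $\Cay(G,C)$, where $C$ runs over the classes of the associated Schur ring. Hence a Schurian Schur ring and its orbital partition determine each other.

The following observation is standard. For Schurian rings it is also the starting point of \cite{MorrisSpiga}.

\begin{Lem}\label{lem:rank}
A Schur ring $S\ne\CG$ has at most $3n/4$ classes.
\end{Lem}
\begin{proof}
The elements $g\in G$ that lie in $S$ form a proper subgroup. Thus at most $n/2$ classes are singletons.
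\end{proof}

An intersection of Schur rings over $G$ is again a Schur ring \cite[Section 3]{Misseldine}. So for a Schur ring $A$ and a set $X\subseteq G$, there is a smallest Schur ring $\langle A,X\rangle$ containing $A$ and $\overline X$.

\section{Counting Schurian Schur Rings}\label{sec:schurian}

We will count the orbital partitions of all overgroups of a fixed permutation group whose orbits are mostly long.

\begin{Def}
Let $1\le s\le n$. A group $K\le\Sym(V)$ is \emph{$s$-spread} if at most $n/\sqrt s$ points lie in $K$-orbits of length less than $s$. A \emph{sample} for such a group is a random set $B\subseteq V$ that contains all of those points, and contains each other point independently with probability $1/\sqrt s$.
\end{Def}

The expected size of a sample is at most $2n/\sqrt s$.

\begin{Lem}\label{lem:hit}
Let $B$ be a sample for an $s$-spread group $K$. Then each orbital of $K$ meets $B\times B$ with probability at least $1/5$.
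\end{Lem}
\begin{proof}
An orbital $\Delta$ lies in $O\times O'$ for some orbits $O$ and $O'$, and it projects onto both. If both orbits have length less than $s$, then $\Delta\subseteq B\times B$. If exactly one does, then $B$ need only meet the other. This has probability at least $1-(1-1/\sqrt s)^s\ge1-e^{-1}$.

Suppose that $|O|,|O'|\ge s$. Each point occurs in at most $|\Delta|/|O|+|\Delta|/|O'|\le2|\Delta|/s$ pairs of $\Delta$. Take a maximal family of pairs of $\Delta$, no two of which share a point, and let $m$ be its size. Every pair of $\Delta$ contains one of the at most $2m$ points used, so $m\ge s/4$. These $m$ pairs lie in $B\times B$ independently, each with probability at least $1/s$. Hence $B\times B$ misses $\Delta$ with probability at most $(1-1/s)^{s/4}\le e^{-1/4}<4/5$.
\end{proof}

The merging argument in the next proof is the one familiar from Bor\r{u}vka's spanning tree algorithm.

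\begin{Prop}\label{prop:sampling}
Let $K\le\Sym(V)$ be $s$-spread. Then the groups $\Gamma$ with $K\le\Gamma\le\Sym(V)$ have at most $\exp(O(n\log^2n/\sqrt s))$ distinct orbital partitions.
\end{Prop}
\begin{proof}
Fix $\Gamma$ and let $t=\lceil20\log(2n^2)\rceil$. Choose samples $B_1,\ldots,B_t$ and uniformly random elements $\sigma_1,\ldots,\sigma_t\in\Gamma$, all independently. Let $\mathcal P_0$ be the orbital partition of $K$. Obtain $\mathcal P_i$ from $\mathcal P_{i-1}$ by merging the cell of $(a,b)$ with the cell of $(a^{\sigma_i},b^{\sigma_i})$, for all $a,b\in B_i$. Every cell of $\mathcal P_i$ lies inside an orbital of $\Gamma$. Let $D_i$ be the number of cells of $\mathcal P_i$ minus the number of orbitals of $\Gamma$.

Condition on $\mathcal P_{i-1}$. Set aside one largest cell in each orbital of $\Gamma$. There remain $D_{i-1}$ cells, and each of them fills at most half of its orbital. Such a cell contains an orbital of $K$, so by Lemma \ref{lem:hit} it meets $B_i\times B_i$ with probability at least $1/5$. If it does, choose a pair in the intersection without looking at $\sigma_i$. The image of this pair under $\sigma_i$ is uniformly distributed on its $\Gamma$-orbital, so it leaves the cell with probability at least $1/2$.

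Thus on average at least $D_{i-1}/10$ cells are merged with some other cell. The number of cells drops by at least half the number of cells so merged. Therefore $\mathbb ED_i\le\frac{19}{20}\mathbb ED_{i-1}$, and
\[\Pr(D_t\ge1)\le\mathbb ED_t\le n^2e^{-t/20}\le1/2.\]
By Markov's inequality, $\sum_i|B_i|>4tn/\sqrt s$ has probability less than $1/2$. So for some choice of the $B_i$ and $\sigma_i$ we have both $D_t=0$ and $\sum_i|B_i|\le4tn/\sqrt s$.

For this choice, $\mathcal P_t$ is the orbital partition of $\Gamma$. It is determined by $K$ and the set of triples
\[\{(i,b,b^{\sigma_i}):1\le i\le t,\ b\in B_i\}.\]
There are at most $(tn^2+1)^{4tn/\sqrt s}=\exp(O(n\log^2n/\sqrt s))$ possibilities for this set.
\end{proof}

\begin{Thm}\label{thm:schurian}
A group of order $n$ has at most $\exp(O(\sqrt n\log^2n))$ Schurian Schur rings.
\end{Thm}
\begin{proof}
The regular group $G$ is $n$-spread. Apply Proposition \ref{prop:sampling} with $K=G$.
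\end{proof}

\begin{Thm}\label{thm:BG}
Let $G$ be a group of order $n$. The number of sets $X\subseteq G$ with $\Aut(\Cay(G,X))\ne G$ is at most $2^{3n/4+O(\sqrt n\log^2n)}$. If $G$ has a central involution lying in a subgroup of index $2$, then this number is at least $2^{3n/4}$.
\end{Thm}
\begin{proof}
If $\Gamma=\Aut(\Cay(G,X))$ is larger than $G$, then the Schur ring of $\Gamma$ is not $\CG$, and $X$ is a union of its classes. The upper bound now follows from Theorem \ref{thm:schurian} and Lemma \ref{lem:rank}.

Let $z$ be a central involution in a subgroup $H$ of index $2$. Let $\sigma$ fix $H$ pointwise and send $g$ to $gz$ for $g\notin H$. Then $a^\sigma(b^\sigma)^{-1}$ equals $ab^{-1}$ if $ab^{-1}\in H$, and equals $ab^{-1}z$ otherwise. So $\sigma$ is an automorphism of $\Cay(G,X)$ whenever $X\setminus H$ is a union of cosets of $\langle z\rangle$. There are $2^{n/2+n/4}$ such sets $X$, and $\sigma\notin G$.
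\end{proof}

The lower bound applies, for example, to every $2$-group of order at least $4$. Samples also allow us to pass from subsets of $G$ to isomorphism classes of digraphs.

\begin{Prop}\label{prop:iso}
Any given digraph is isomorphic to $\Cay(G,X)$ for at most $\exp(O(\sqrt n\log^2n))$ sets $X\subseteq G$.
\end{Prop}
\begin{proof}
Let $B$ be the union of $t=\lceil10\log n\rceil$ independent samples for $G$. By Lemma \ref{lem:hit}, the set $B\times B$ misses one of the $n$ orbitals with probability at most $n(4/5)^t<1/2$. Hence we may fix $B$ with $|B|=O(\sqrt n\log n)$ such that every $g\in G$ has the form $ab^{-1}$ with $a,b\in B$. If $f$ is an isomorphism from $\Cay(G,X)$ to the given digraph, then $ab^{-1}\in X$ exactly when $(f(b),f(a))$ is an arc. So $X$ is determined by $f|_B$, for which there are at most $n^{|B|}$ choices.
\end{proof}

\section{Counting Vertex-Transitive Graphs}\label{sec:VT}

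A transitive group need not have a regular subgroup. However, a single permutation with long cycles can play the role of $K$, and such a permutation is known up to relabeling once its cycle type is known.

\begin{Thm}\label{thm:schemes}
Let $p$ be a prime divisor of $n$. The orbital partitions of the transitive groups of degree $n$ fall into at most $\exp(O(n\log^2n/\sqrt p))$ isomorphism classes.
\end{Thm}
\begin{proof}
Let $\Gamma$ be transitive of degree $n$, and let $Q$ be a Sylow $p$-subgroup. The point stabilizers of $\Gamma$ have index divisible by $p$, so $Q$ fixes no point. Hence $Q$ has at most $n/p$ orbits. The number of orbits is the average number of fixed points of an element of $Q$, so some $g\in Q$ fixes at most $n/p$ points. All other cycles of $g$ have length at least $p$, and therefore $\langle g\rangle$ is $p$-spread.

There are $\exp(O(\sqrt n))$ cycle types of degree $n$, and $\sqrt n\le n/\sqrt p$. After relabeling the points, we may assume that $g$ is a prescribed representative of its type. Now apply Proposition \ref{prop:sampling} with $K=\langle g\rangle$.
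\end{proof}

It remains to bound the number of graphs that share an orbital partition. For a transitive group $\Gamma$, let $u(\Gamma)$ be the number of its orbits on unordered pairs of distinct points. Then $\Gamma$ preserves exactly $2^{u(\Gamma)}$ graphs on $V$, and these depend only on its orbital partition. Each such orbit is the edge set of a regular graph. Fix $\alpha\in V$, and let $w(\beta)$ be the valency of the graph that has $\{\alpha,\beta\}$ as an edge. Then
\begin{equation}\label{eq:u}
u(\Gamma)=\sum_{\beta\ne\alpha}\frac1{w(\beta)}.
\end{equation}
Here $w(\beta)$ is the length of the suborbit of $\beta$ if that suborbit is self-paired, and is twice that length otherwise. In particular, $u(\Gamma)$ is less than the rank.

\begin{Lem}\label{lem:even}
If $\Gamma$ is transitive and has no regular subgroup, then $u(\Gamma)\le11n/16$.
\end{Lem}
\begin{proof}
Let $P=\Gamma_\alpha\ne1$, and let $F$ be its block of fixed points. If $|F|\le n/3$, then $u(\Gamma)\le2n/3$ by \eqref{eq:rank}. So assume that $|F|=n/2$. The other points form a second block $F'$, and they have a common stabilizer $P'$ with $P\cap P'=1$. Thus all suborbits in $F'$ have length $|P|$. If $|P|\ge3$, then $u(\Gamma)\le n/2+n/6$. So assume that $P=\langle a\rangle$ has order $2$.

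The group $N=N_\Gamma(P)$ has index $2$ in $\Gamma$ and order $n$, and $H=N/P\cong N/P'$ is regular on $F$. For $h\in H$, the suborbit $\{\alpha^h\}$ is self-paired exactly when $h^2=1$. If $H$ is not an elementary abelian $2$-group, then, as is well known, at most $3/4$ of its elements satisfy $h^2=1$. In that case \eqref{eq:u} gives
\[u(\Gamma)\le\frac78\cdot\frac n2+\frac n4=\frac{11n}{16}.\]
So assume that $H$ is an elementary abelian $2$-group. Then so is $N$, since it embeds in $N/P\times N/P'$. If no suborbit in $F'$ is self-paired, then $u(\Gamma)\le n/2+n/8$.

In the remaining case, some $\tau\in\Gamma$ interchanges $\alpha$ with a point of $F'$. Then $\tau^2\in P\cap P'=1$. Also $a^\tau$ generates $P'$, so $a^\tau\ne a$. The subgroup $J=\{xx^\tau:x\in N\}$ is centralized by $\tau$, and hence $a\notin J$. Choose a subgroup $U$ of index $2$ in $N$ that contains $J$ but not $a$. Since $x^\tau=x(xx^\tau)$, the element $\tau$ normalizes $U$. Since $U\cap P=1$, the group $U$ is regular on $F$. Therefore $U\langle\tau\rangle$ is a regular subgroup of $\Gamma$, a contradiction.
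\end{proof}

\begin{Lem}\label{lem:odd}
If $\Gamma$ is transitive of odd degree and has no regular subgroup, then $u(\Gamma)\le5n/12$.
\end{Lem}
\begin{proof}
For $\beta\in V$, let $Z(\beta)$ be the union of the $\Gamma_\beta$-orbits of length at most $2$. These sets all have the same size $m$, and $\gamma\in Z(\beta)$ if and only if $\beta\in Z(\gamma)$. A regular graph of odd order has even valency. So $w(\beta)\ge2$ for all $\beta\ne\alpha$, and $w(\beta)\ge4$ for $\beta\notin Z(\alpha)$. If $m\le2n/3$, then \eqref{eq:u} gives $u(\Gamma)\le m/2+(n-m)/4\le5n/12$. We assume that $m>2n/3$ and derive a contradiction.

Let $P=\Gamma_\alpha$. An element of odd order that fixes $\beta$ also fixes $Z(\beta)$ pointwise. Any two of the sets $Z(\beta)$ meet, so an element of odd order in $P$ fixes every point. Thus $P$ is a $2$-group. As $n$ is odd, $P$ is a Sylow $2$-subgroup of $\Gamma$. As the action is faithful, $\Gamma$ has no nontrivial normal $2$-subgroup.

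By Baer's theorem \cite[Theorem 2.13]{Isaacs}, every involution $x\in\Gamma$ therefore inverts an element of odd prime order $p$. The resulting dihedral group contains $p\ge3$ conjugates of $x$, and any two of them generate it. No two of them fix a common point, because point stabilizers are $2$-groups. Hence $x$ fixes at most $n/3$ points. It follows that every nontrivial subgroup of $P$ fixes at most $n/3$ points. The square of any element of $P$ fixes $Z(\alpha)$ pointwise, so it is trivial. Thus all point stabilizers are elementary abelian.

If $|P|\le2$, then $\Gamma$ has a normal $2$-complement, and this is a regular subgroup. So $|P|\ge4$. Choose $\beta\in Z(\alpha)$ not fixed by $P$, and let $A=\Gamma_\alpha\cap\Gamma_\beta$. This is a nontrivial subgroup of index $2$ in both $\Gamma_\alpha$ and $\Gamma_\beta$. Since $|Z(\alpha)\cap Z(\beta)|>n/3$, some $\gamma\in Z(\alpha)\cap Z(\beta)$ is not fixed by $A$.

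Put $A'=\Gamma_\alpha\cap\Gamma_\gamma$ and $A''=\Gamma_\beta\cap\Gamma_\gamma$. These have index at most $2$ in $\Gamma_\alpha$ and $\Gamma_\beta$, respectively, and neither contains $A$. So $\Gamma_\alpha=AA'$ and $\Gamma_\beta=AA''$. Now $A''$ commutes with $A$ inside $\Gamma_\beta$, and with $A'$ inside $\Gamma_\gamma$. Hence $PA''$ is a $2$-group, which forces $A''\le P$. Then $\Gamma_\beta=P$, contrary to the choice of $\beta$.
\end{proof}

\begin{Thm}\label{thm:MP}
Let $p$ be the largest prime divisor of $n$, and let $E=n\log^2n/\sqrt p$. Count graphs and digraphs up to isomorphism.
\begin{enumerate}[(a)]
\item Among the vertex-transitive graphs of order $n$, the proportion that are not Cayley graphs is at most $2^{-n/16+O(E)}$.
\item Among the vertex-transitive digraphs of order $n$, the proportion whose automorphism group is not regular is at most $2^{-n/4+O(E)}$.
\end{enumerate}
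If $p\ge\log^5n$, then $E\le n/\sqrt{\log n}$, so both proportions tend to $0$ exponentially fast.
\end{Thm}
\begin{proof}
A graph is a Cayley graph exactly when its automorphism group has a regular subgroup. By Theorem \ref{thm:schemes} and Lemmas \ref{lem:even} and \ref{lem:odd}, the number of vertex-transitive non-Cayley graphs of order $n$ is at most $2^{11n/16+O(E)}$ for even $n$, and at most $2^{5n/12+O(E)}$ for odd $n$.

For even $n$, the dihedral group of order $n$ has at least $2^{3n/4-1}$ inverse-closed subsets avoiding $1$. For odd $n$, the cyclic group has $2^{(n-1)/2}$. Note that $\sqrt n\log^2n\le E$. So by Proposition \ref{prop:iso}, there are at least $2^{3n/4-O(E)}$ Cayley graphs of order $n$ in the even case, and at least $2^{n/2-O(E)}$ in the odd case. Dividing proves (a).

By Theorem \ref{thm:schemes} and \eqref{eq:rank}, at most $2^{3n/4+O(E)}$ vertex-transitive digraphs of order $n$ have a non-regular automorphism group. By Proposition \ref{prop:iso}, there are at least $2^{n-O(E)}$ Cayley digraphs of order $n$. This proves (b).
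\end{proof}

\section{An Entropy for Subalgebras of the Group Algebra}\label{sec:entropy}

We now prepare to count Schur rings that need not be Schurian. Regard $\CG$ as a matrix algebra through the regular representation, so that $(\sum a_gg)^*=\sum\bar a_gg^{-1}$. The normalized trace is $\tau(\sum a_gg)=a_1$. For $1\le r<\infty$, put
\[\|a\|_r=\tau\big((a^*a)^{r/2}\big)^{1/r}.\]
These normalized Schatten norms satisfy H\"older's inequality and the usual interpolation inequalities. We have $\|a\|_2^2=\sum|a_g|^2$ and $|a_g|\le\|a\|_1$ for all $g$.

Let $A$ be a unital $*$-subalgebra of $\CG$, such as a Schur ring. The orthogonal projection $E_A$ onto $A$ is the trace-preserving conditional expectation, so $\|E_Aa\|_1\le\|a\|_1$. If $A$ is a Schur ring, then $E_A$ averages the coefficients over each class.

\begin{Def}
Write $A\cong\bigoplus_\varphi M_{d_\varphi}(\C)$. Let $z_\varphi$ be the identity of the summand $\varphi$, and let $t_\varphi$ be the trace $\tau$ of a minimal projection in that summand. The \emph{entropy} of $A$ is
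\[\Psi(A)=\sum_\varphi d_\varphi t_\varphi\log\frac{d_\varphi}{t_\varphi}.\]
\end{Def}

Differences of such sums occur in the formula of Pimsner and Popa \cite{PimsnerPopa} for the relative entropy of finite-dimensional algebras. Part (a) below is modeled on their bound for entropy in terms of index, and part (b) is an inequality of Pinsker type.

\begin{Prop}\label{prop:entropy}
Let $A\subseteq B$ be unital $*$-subalgebras of $\CG$, and let $\delta=\Psi(B)-\Psi(A)$. Then
\begin{enumerate}[(a)]
\item $0\le\delta\le\log(1+\dim B-\dim A)$,
\item $\|b-E_Ab\|_1\le12\sqrt\delta\,\|b\|_2$ for all $b\in B$.
\end{enumerate}
\end{Prop}
\begin{proof}
Index the summands of $A$ by $\varphi$ and those of $B$ by $\theta$. Let $m_{\theta\varphi}$ be the multiplicity of $\varphi$ in the restriction of $\theta$ to $A$. Then
\[d_\theta=\sum_\varphi m_{\theta\varphi}d_\varphi,\qquad t_\varphi=\sum_\theta m_{\theta\varphi}t_\theta,\qquad\tau(z_\theta z_\varphi)=m_{\theta\varphi}d_\varphi t_\theta.\]
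The numbers $\tau(z_\theta z_\varphi)$ sum to $1$, and their marginals are $d_\theta t_\theta$ and $d_\varphi t_\varphi$. Hence
\begin{equation}\label{eq:delta}
\delta=\sum_{m_{\theta\varphi}>0}\tau(z_\theta z_\varphi)\log\rho_{\theta\varphi},\qquad\text{where}\quad\rho_{\theta\varphi}=\frac{d_\theta}{d_\varphi}\cdot\frac{t_\varphi}{t_\theta}.
\end{equation}
Both factors of $\rho_{\theta\varphi}$ are at least $1$, so $\delta\ge0$.

Let $D=\dim B-\dim A$. Since $B=\bigoplus z_\varphi B$ and $A=\bigoplus z_\varphi A$ as vector spaces,
\[d_\varphi\sum_\theta m_{\theta\varphi}d_\theta=\dim z_\varphi B\le d_\varphi^2+D\le d_\varphi^2(1+D).\]
Applying Jensen's inequality to \eqref{eq:delta} gives
\[e^\delta\le\sum_{\theta,\varphi}m_{\theta\varphi}d_\theta t_\varphi\le(1+D)\sum_\varphi d_\varphi t_\varphi=1+D.\]
This proves (a).

Call a pair $(\theta,\varphi)$ \emph{good} if $m_{\theta\varphi}>0$ and $\rho_{\theta\varphi}<2$. For a good pair, $d_\varphi>d_\theta/2$ and $t_\theta>t_\varphi/2$. So $m_{\theta\varphi}=1$, and no $\theta$ or $\varphi$ occurs in two good pairs. Let $e$ be the sum of $z_\theta z_\varphi$ over the good pairs. This projection commutes with $A$, and $\tau(1-e)\le\delta/\log2$ by \eqref{eq:delta}. Moreover,
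\[eBe=\bigoplus_{(\theta,\varphi)\text{ good}}z_\theta z_\varphi Bz_\varphi=\bigoplus_{(\theta,\varphi)\text{ good}}z_\theta z_\varphi A.\]
Given $b\in B$, we can therefore write $ebe=ea$, where $a\in A$ is supported on the summands that occur in good pairs. Since $t_\varphi<2t_\theta$ for these pairs, $\|a\|_2^2\le2\|ea\|_2^2\le2\|b\|_2^2$.

Put $c=b-a$. Then $ece=0$, so $c=(1-e)c+ec(1-e)$. By H\"older's inequality,
\[\|c\|_1\le2\|1-e\|_2\|c\|_2\le2\sqrt{\delta/\log2}\,(1+\sqrt2)\|b\|_2\le6\sqrt\delta\,\|b\|_2.\]
Finally, $b-E_Ab=c-E_Ac$ has norm at most $2\|c\|_1$, which proves (b).
\end{proof}

\begin{Def}
Let $A$ be a Schur ring. A set $X$ \emph{splits} $A$ if it is a nonempty proper subset of a class of $A$. The \emph{gain} and the \emph{weight} of such a set are
\[\delta_A(X)=\Psi(\langle A,X\rangle)-\Psi(A),\qquad\omega_A(X)=|X|\min\{\delta_A(X),1\}.\]
\end{Def}

If $X$ lies in the class $C$, then Proposition \ref{prop:entropy}(b) gives
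\begin{equation}\label{eq:near}
\Big\|\overline X-\frac{|X|}{|C|}\overline C\Big\|_1\le12\sqrt{\delta_A(X)|X|}.
\end{equation}
The element on the left has a coefficient of absolute value at least $1/2$. Therefore
\begin{equation}\label{eq:min}
1/576\le\omega_A(X)\le n.
\end{equation}

\begin{Cor}\label{cor:chain}
Every strictly increasing chain of Schur rings over $G$ has length $O(\sqrt n\log n)$.
\end{Cor}
\begin{proof}
Let $A_0\subsetneq\cdots\subsetneq A_\ell$ be a chain. Choose a class $X_i$ of $A_i$ that fills at most half of a class of $A_{i-1}$. The class of a given element can be halved at most $\log_2n$ times, so $\sum|X_i|\le n\log_2n$. By \eqref{eq:min} and Proposition \ref{prop:entropy}(a),
\[\sum_i\frac1{|X_i|}\le576\sum_i\big(\Psi(A_i)-\Psi(A_{i-1})\big)\le576\log n.\]
The Cauchy--Schwarz inequality now gives $\ell^2=O(n\log^2n)$.
\end{proof}

\section{Counting Schur Rings over Arbitrary Groups}\label{sec:all}

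We first show that few sets have small weight. Let
\[\kappa(y)=y\log^2(9n/y),\]
which is an increasing function on $(0,n]$. The proof uses the standard device of testing against random signs to bound a Vapnik--Chervonenkis dimension.

\begin{Prop}\label{prop:few}
Let $A$ be a Schur ring over $G$, and let $1/576\le y\le n$. At most $\exp(O(\kappa(y)))$ sets $X$ split $A$ and satisfy $\omega_A(X)\le y$.
\end{Prop}
\begin{proof}
There are at most $n^2=\exp(O(\kappa(y)))$ choices for the size $s$ of $X$ and the class $C$ containing it. Fix both, and let $\mathcal X$ be the resulting family of sets. Suppose that $\mathcal X$ \emph{shatters} a nonempty set $R\subseteq G$, that is, every subset of $R$ has the form $X\cap R$ with $X\in\mathcal X$. We claim that
\begin{equation}\label{eq:VC}
|R|=O(y\log(9n/y)).
\end{equation}
If $s\le y$ this is clear, since $|R|\le s$. So let $s>y$. Then $\delta_A(X)|X|\le y$ for all $X\in\mathcal X$.

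Put $q=\lceil\log(9n/y)\rceil$, and let $\xi=\sum_{g\in R}\xi_gg$ have independent random coefficients $\pm1$. Expand $\tau((\xi^*\xi)^q)$ as a sum over $2q$-tuples from $R$. A tuple contributes to the expectation only if each of its entries occurs an even number of times, and it then contributes $0$ or $1$. There are at most $(2q-1)!!\,|R|^q\le(2q|R|)^q$ such tuples. So we may fix the signs in such a way that $\|\xi\|_{2q}\le\sqrt{2q|R|}$.

Choose $X,X'\in\mathcal X$ that meet $R$ exactly where $\xi_g=1$ and where $\xi_g=-1$, respectively. Put $f=\overline X-\overline{X'}$. Then $\tau(\xi^*f)=|R|$ and $\|f\|_2\le\sqrt n$, while $\|f\|_1\le24\sqrt y$ by \eqref{eq:near}. Let $r$ be the exponent conjugate to $2q$. Interpolation gives
\[\|f\|_r\le\|f\|_1^{1-1/q}\|f\|_2^{1/q}\le24\sqrt y\,(n/y)^{1/(2q)}\le40\sqrt y.\]
By H\"older's inequality, $|R|\le40\sqrt y\sqrt{2q|R|}$. This proves \eqref{eq:VC}.

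Let $v\ge y$ be an upper bound for $|R|$ of the form \eqref{eq:VC}. If $v>n$, then $|\mathcal X|\le2^n\le e^v$. Otherwise, Sauer's lemma \cite{Sauer} gives
\[|\mathcal X|\le\sum_{i\le v}\binom ni\le(en/v)^v\le(en/y)^v.\]
In both cases $|\mathcal X|\le\exp(O(\kappa(y)))$.
\end{proof}

Define the \emph{price} of a splitting set $X$ to be $\kappa(\omega_A(X))$. By \eqref{eq:min}, every price is at least $1/576$. By Proposition \ref{prop:few}, at most $e^{O(x)}$ sets have price at most $x$. Group the prices into intervals of length $1/576$ and sum a geometric series. This yields an absolute constant $\lambda$ such that, for every Schur ring $A$,
\begin{equation}\label{eq:kraft}
\sum_{X\text{ splits }A}e^{-\lambda\kappa(\omega_A(X))}\le\frac12.
\end{equation}

Let $A_0$ be the Schur ring with classes $\{1\}$ and $G\setminus\{1\}$. Call a sequence $X_1,\ldots,X_\ell$, with $\ell\ge0$, \emph{admissible} if each $X_i$ splits $A_{i-1}$, where $A_i=\langle A_{i-1},X_i\rangle$. Its \emph{total price} is $\sum_i\kappa(\omega_{A_{i-1}}(X_i))$.

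\begin{Cor}\label{cor:sequences}
At most $2e^{\lambda x}$ admissible sequences have total price at most $x$.
\end{Cor}
\begin{proof}
By \eqref{eq:kraft} and induction on $\ell$, the sum of $e^{-\lambda\cdot\text{total price}}$ over the admissible sequences of length $\ell$ is at most $2^{-\ell}$. The sum over all lengths is therefore at most $2$.
\end{proof}

\begin{Thm}\label{thm:all}
Let $G$ be a group of order $n$, and let $1\le k\le n$. The number of Schur rings over $G$ whose classes all have at most $k$ elements is at most $\exp(O(k\log^3(2n/k)))$. In particular, $G$ has at most $2^{O(n)}$ Schur rings.
\end{Thm}
\begin{proof}
Let $S$ be such a ring. Starting from $A_0$, adjoin the classes of $S$ in order of increasing size, and skip any class that already lies in the current ring. This produces an admissible sequence with $A_\ell=S$. By Corollary \ref{cor:sequences}, it suffices to show that its total price is $O(k\log^3(2n/k))$.

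Fix $j\ge0$ with $h=k/2^j\ge1$, and put $m=n/h$. Consider the steps at which $h/2<|X_i|\le h$. The ring $S$ has fewer than $2m$ classes of size greater than $h/2$, so there are fewer than $2m$ such steps. When the first of them begins, the current ring contains all the other classes of $S$, so its codimension in $S$ is less than $2m$. By Proposition \ref{prop:entropy}(a), the gains of these steps add up to at most $\log(1+2m)$.

A step with gain $\delta$ has price at most $\kappa(h\min\{\delta,1\})$. This is at most $h\delta\log^2(9m^2)$ if $\delta\ge1/m$, and at most $\kappa(h/m)=(h/m)\log^2(9m^2)$ otherwise. So the prices of these steps add up to at most
\[h\big(\log(1+2m)+2\big)\log^2(9m^2)=O(h\log^3(2m)).\]
Summing over $j$ bounds the total price by
\[O\Big(\sum_{j\ge0}\frac k{2^j}\log^3\frac{2^{j+1}n}k\Big)=O\Big(k\log^3\frac{2n}k\Big).\]
The last assertion is the case $k=n$.
\end{proof}

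\begin{Cor}\label{cor:generic}
Let $X$ be a uniformly random subset of $G$. The probability that $\overline X$ lies in a Schur ring other than $\CG$ is $O(n^{-1/2})$.
\end{Cor}
\begin{proof}
We may assume that $n$ is large. By Theorem \ref{thm:all}, there is an absolute $\varepsilon>0$ such that at most $2^{n/8}$ Schur rings have all classes of size at most $\varepsilon n$. By Lemma \ref{lem:rank}, the proper ones among them account for at most $2^{7n/8}$ sets $X$.

It remains to consider Schur rings with a class of size greater than $\varepsilon n$. The coefficient of $g$ in $\overline X\,\overline X^*$ is $a(g)=|X\cap gX|$. This function is constant on the classes of any Schur ring containing $\overline X$. Fix $g,h\ne1$ with $h\ne g^{\pm1}$. We claim that $a(g)=a(h)$ has probability $O(n^{-1/2})$.

The graph that joins each $y\in G$ to $g^{\pm1}y$ and $h^{\pm1}y$ has valency at most $4$. So it has a set $I$ of at least $n/17$ vertices at pairwise distance at least $3$. Let $\chi$ be the indicator function of $X$, and condition on its values outside $I$. Then $a(g)-a(h)$ is a constant plus $\sum_{y\in I}c_y\chi(y)$, where
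\[c_y=\chi(gy)+\chi(g^{-1}y)-\chi(hy)-\chi(h^{-1}y).\]
Before conditioning, the $c_y$ are independent, and each is nonzero with probability at least $1/2$. So at least $|I|/4$ of them are nonzero, except with probability $O(1/n)$. The claim now follows from Erd\H{o}s's theorem \cite{Erdos} that a random subsum of $N$ nonzero real numbers takes any given value with probability $O(N^{-1/2})$.

A class of size greater than $\varepsilon n$ supplies at least $\varepsilon n(\varepsilon n-2)$ pairs $(g,h)$ as above with $a(g)=a(h)$. The expected number of such pairs is $O(n^{3/2})$, so Markov's inequality finishes the proof.
\end{proof}

We close with a familiar example that shows how far these bounds could be improved (compare \cite{HHP}). Let $G$ be the additive group of $\F_q^2$, so that $n=q^2$. Written multiplicatively, distinct lines $L$ and $L'$ through the origin satisfy $\overline L\,\overline{L'}=\overline G$ and $\overline L^2=q\overline L$. Hence every partition of the set of $q+1$ lines affords a Schur ring. This gives a chain of length $\sqrt n$, so Corollary \ref{cor:chain} is sharp up to its logarithmic factor.

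The partitions into parts of at most two lines give at least $\lfloor q/2\rfloor!$ Schur rings whose classes have fewer than $2q$ elements. Tensoring with the group algebra of another group does not change the class sizes. So for large $k\le\sqrt n$, an elementary abelian $2$-group of order $n$ has at least $\exp(ck\log k)$ Schur rings with all classes of size at most $k$, where $c>0$ is absolute. In this range, Theorem \ref{thm:all} is therefore sharp up to logarithmic factors in the exponent.

Using all partitions of the lines gives $\exp((\frac12+o(1))\sqrt n\log n)$ Schur rings over $\F_q^2$. We do not know where the largest number of Schur rings over a group of order $n$ lies between this and $2^{O(n)}$.

\end{document}
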